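\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{condition}[thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\Rect}{\mathrm{Rect}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\negl}{O(T^{-\infty})}

\title{The critical bias for phase ordering in the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

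\begin{document}
\maketitle

\begin{abstract}
We study the Allen--Cahn equation $\partial_tu=\Delta u+u-u^3$ on $\R^d$, $d\geq2$, started from a random mixture of its two stable phases. Suppose that the initial datum is $+1$ with probability $p$ and $-1$ otherwise, independently on each unit cube. We prove that for every $p>1/2$ the solution converges to $+1$ almost surely. The same holds for data built from a stationary Gaussian field with polynomially decaying covariance and an arbitrarily small positive mean. This settles, for the standard PDE model of phase ordering, the question of whether every bias is decisive. The corresponding conjecture for Ising dynamics remains open. The proof applies to the evolving solution the sharp threshold method that Rivera and Vanneuville used for Bargmann--Fock percolation. A KKL-type inequality shows that long straight paths in the minority phase are rare at all times. Sprinkling provides a nearly stable solution, and a monotonicity formula shows that nearly stable interfaces without straight pieces disappear.
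\end{abstract}

\tableofcontents

\section{Main results}\label{s.main}

Let $d\geq2$. The subject of this article is the long-time behaviour of the \textbf{Allen--Cahn equation}
\begin{equation}\label{e.AC}
\partial_tu=\Delta u+u-u^3\quad\text{in }(0,\infty)\times\R^d,\qquad u(0,\cdot)=u_0,
\end{equation}
for a random initial datum $u_0:\R^d\to[-1,1]$. The constants $\pm1$ are stable equilibria of equal energy. Equation~\eqref{e.AC} is the standard continuum model for the ordering of a two-phase system after a quench~\cite{AC,Bray}. Domains of the two phases form, and the walls between them then move approximately by mean curvature~\cite{ESS,Ilm}. A flat wall does not move, so the equation favours neither phase. We say that $u$ \textbf{orders to $+1$} if $u(t,\cdot)\to1$ locally uniformly as $t\to\infty$. Does an arbitrarily small initial excess of the phase $+1$ force this to happen?

The question is best known in its lattice form. Run the zero-temperature Glauber dynamics of the Ising model on $\Z^d$ from independent spins that equal $+1$ with probability $p$. Let $p_c(d)$ be the infimum of those $p$ for which a.s.\ every spin is eventually $+1$.

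\begin{thm}[\cite{FSS,Mor}]
For every $d\geq2$ we have $1/2\leq p_c(d)<1$. Moreover, $p_c(d)\to1/2$ as $d\to\infty$.
\end{thm}

\begin{conj}[Folklore, see~\cite{Mor,GS}]\label{c.ising}
For every $d\geq2$, $p_c(d)=1/2$.
\end{conj}

In a fixed dimension, the results on the lattice require a strong bias. This includes the recent theorem of Gheissari and Sly~\cite{GS} on the planar dynamics at low temperature. For~\eqref{e.AC}, we know of no earlier result on the limit $t\to\infty$ that covers a small bias, in any dimension $d\geq2$. Our main result is the analogue of Conjecture~\ref{c.ising} for~\eqref{e.AC}.

\begin{thm}\label{t.iid}
Let $d\geq2$. Let $u_0$ be constant on each cube $x+[-\frac12,\frac12)^d$, $x\in\Z^d$, with independent values equal to $+1$ with probability $p$ and to $-1$ otherwise. Then $u$ orders to $+1$ almost surely if $p>1/2$, and with probability $0$ if $p\leq1/2$.
\end{thm}

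Independence is not needed. We work under the following assumption.

\begin{condition}\label{a.f}
The field $f$ is a centered stationary Gaussian field of variance $1$ on $\X=\Z^d$ or $\X=\R^d$, a.s.\ continuous in the second case. Its law is invariant under rotations by $\pi/2$ in the coordinate planes. Its covariance $\kappa(x)=\E[f(0)f(x)]$ satisfies $|\kappa(x)|\leq C|x|^{-\alpha}$ for some $C,\alpha>0$. The function $F:\R\to[-1,1]$ is odd, non-decreasing and not identically zero.
\end{condition}

When $\X=\Z^d$, we extend functions on $\X$ to $\R^d$ by making them constant on the cubes of Theorem~\ref{t.iid}. For $\ell\in\R$, let $u^\ell$ be the solution of~\eqref{e.AC} with initial datum
\[
u_0^\ell(x)=F\big(f(x)+\ell\big).
\]
No sign is imposed on $\kappa$, so the Bargmann--Fock field and the monochromatic random waves are both allowed.

\begin{thm}\label{t.gauss}
Assume Condition~\ref{a.f}. If $\ell>0$, then almost surely
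\[
\sup_{|x|\leq\sqrt t}\big|u^\ell(t,x)-1\big|\longrightarrow0\qquad\text{as }t\to\infty.
\]
If $\ell\leq0$, then $u^\ell$ orders to $+1$ with probability $0$.
\end{thm}

Theorem~\ref{t.gauss} follows from a quantitative estimate.

\begin{thm}\label{t.quant}
Assume Condition~\ref{a.f} and let $\ell>0$. There is $c>0$ such that, for all large $T$,
\[
\Pro\Big[u^\ell(t,x)\geq1-\tfrac1T\ \text{ for all }t\in[T,2T]\text{ and }|x|\leq2\sqrt T\Big]\geq1-e^{-c\sqrt{\log T}}.
\]
\end{thm}

We do not expect this probability bound to be sharp. We also stress that Conjecture~\ref{c.ising} itself is not proved here: our argument uses that all the randomness lies in the initial datum.

The percolation properties of $u_0$ do not explain these theorems. For $d\geq3$ and small bias, both phases can percolate initially~\cite{CR,DRRV}, so the minority is not a union of droplets. For $d=2$, nearby droplets can merge under~\eqref{e.AC}. What we use is the \emph{method} by which Rivera and Vanneuville~\cite{RV} showed that the critical level of planar Bargmann--Fock percolation is $0$. They combine the symmetry between the two phases at level $0$, a Kahn--Kalai--Linial (KKL) inequality for correlated Gaussian vectors, and sprinkling. We apply this scheme to planar sections of $u^\ell(t,\cdot)$. By the comparison principle, the resulting estimate is uniform in $t$.

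\paragraph{Organization of the paper.}
\begin{itemize}
\item Section~\ref{s.strategy} describes the strategy and states the intermediate results.
\item Section~\ref{s.proofs} deduces the three theorems from them.
\item Sections~\ref{s.KKL} and~\ref{s.sprinkling} contain the probabilistic arguments.
\item Sections~\ref{s.mono} to~\ref{s.criterion} contain the deterministic arguments.
\end{itemize}

\paragraph{Related works.}
\begin{itemize}
\item Hairer, L\^e and Rosati~\cite{HLR} start~\eqref{e.AC} from small, rough, centered Gaussian data. They show that the nodal set of the Bargmann--Fock field emerges and then moves by mean curvature. The sign of that field is therefore a natural initial datum. Weakly critical Gaussian data are studied in~\cite{GRZ}. These works concern scaling limits, rather than the limit $t\to\infty$ for a fixed law.

\item The use of KKL inequalities~\cite{KKL,Tal} to locate a critical point goes back to~\cite{BR}. In~\cite{RV}, the Gaussian inequality of~\cite{KMS} is transferred to correlated vectors through a square root of the covariance matrix. Proposition~\ref{p.KKL} is a variant of this, and we claim no novelty for its method. It follows the hypercontractive approach of~\cite{CEL,Cha,Tan}, which was used for planar Gaussian percolation without positive association in~\cite{MRV}. The averaging over translations comes from~\cite{BKS}.

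\item Bounds on the discrepancy between the two parts of the energy are due to Modica~\cite{Mod} in the elliptic case, and to Ilmanen~\cite{Ilm} and Soner~\cite{Son} in the parabolic case. For stationary solutions, stability controls the curvature of level sets~\cite{SZ,Ton}. Dividing by a positive solution of the linearized equation is a standard device in work on De Giorgi's conjecture~\cite{AmC}. Lemma~\ref{l.mono} is a parabolic counterpart of these ideas.
\end{itemize}

\section{Proof strategy and intermediate results}\label{s.strategy}

The minority phase could survive up to time $T$ in two ways. Its walls could be nearly flat at a scale close to $\sqrt T$. We exclude this by a sharp threshold argument in Subsections~\ref{ss.KKL} and~\ref{ss.cross}. Its walls could also be curved at a much smaller scale but almost in equilibrium, like a periodic minimal surface. Such structures are unstable, and we exclude them by sprinkling in Subsection~\ref{ss.stable}. Subsection~\ref{ss.criterion} states that there is no third possibility.

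\subsection{Standard facts and notation}\label{ss.facts}

A \textbf{solution} is the unique bounded mild solution of~\eqref{e.AC} for a measurable datum with values in $[-1,1]$. We use the following classical facts. A solution is smooth for $t>0$ and takes values in $[-1,1]$. Unless $u_0=1$ a.e.\ or $u_0=-1$ a.e., we have $|u|<1$ for $t>0$. For $t\geq1$, each derivative of $u$ is bounded by a constant depending only on $d$ and on the order of the derivative. If $p_t$ is the heat kernel, any two solutions satisfy
\begin{equation}\label{e.comp}
(u'-u)_+(t,\cdot)\leq e^{t}\,p_t*(u_0'-u_0)_+ .
\end{equation}
In particular, ordered data give ordered solutions. The linearized operator at $u$ is
\[
\calL=\partial_t-\Delta+3u^2-1 .
\]
If $\varphi\geq0$ solves $\calL\varphi=0$ and is bounded on bounded time intervals, then for $s<t$,
\begin{equation}\label{e.lin}
e^{-2(t-s)}p_{t-s}*\varphi(s,\cdot)\leq\varphi(t,\cdot)\leq e^{t-s}p_{t-s}*\varphi(s,\cdot).
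\end{equation}

We write $B(x,\rho)$ for Euclidean balls and $B(\rho)=B(0,\rho)$. The constants $c,C>0$ may change from line to line. They may depend on $d$, $F$, $\ell$ and the law of $f$, but never on $T$ or on a particular solution. For large $T$ we set
\begin{equation}\label{e.scales}
H=(\log T)^{5+8/\alpha},\qquad L=\sqrt T,\qquad R=LH,\qquad r=L/H^2,\qquad\chi(x)=e^{-|x|/L}.
\end{equation}
A quantity is $\negl$ if it is bounded by $C_kT^{-k}$ for every $k$. Examples are $e^{-H}$ and $\int_{|x|>R}\chi$. Note that $|\nabla\chi|\leq\chi/L$.

\subsection{A KKL-type inequality}\label{ss.KKL}

Let $C(\X)$ be the space of continuous real functions on $\X$.

\begin{prop}\label{p.KKL}
Assume Condition~\ref{a.f}. There is $c>0$, depending only on the law of $f$, with the following property. Let $N\geq1$ and $m\geq16$ be integers, let $Q=\X\cap[-N,N]^d$, and let $G:C(\X)\to[0,\infty)$ satisfy
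\[
|G(g)-G(g')|\leq\sup_Q|g-g'|.
\]
Fix $i\in\{1,\dots,d\}$, and put $\theta_kg=g(\cdot+ke_i)$ and $\overline G=\frac1m\sum_{k=0}^{m-1}G\circ\theta_k$. If $\Pro[\overline G(f)=0]\geq1/2$, then
\[
\Pro\big[\overline G(f)\geq s\big]\leq e^{-cs\sqrt{\log m}}\qquad\text{for all }s>0.
\]
\end{prop}

The bound does not depend on $N$. So we never need to know how far information travels under~\eqref{e.AC}.

\subsection{Straight paths in the minority phase}\label{ss.cross}

For $i\in\{1,\dots,d\}$ and $y\in\R^{d-2}$, let $\Pi_i(y)$ be the plane parallel to $e_i$ and $e_{i+1}$ whose other coordinates are given by $y$. Indices are taken modulo $d$. When $d=2$, the space $\R^0$ is a single point of measure $1$.

Let $\Pi$ be one of these planes, let $z\in\Pi$, and let $e$ be a unit vector parallel to $\Pi$. For $j=1,2,3$, let $\Rect_j(z,e)\subset\Pi$ be the closed rectangle centered at $z$ with half-length $(1-\frac j{10})r$ in the direction $e$ and half-width $\frac j{10}r$. An open set \textbf{crosses} a rectangle if it contains a path in the rectangle joining the two short sides.

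\begin{prop}\label{p.cross}
Assume Condition~\ref{a.f} and let $\ell>0$. There is $c>0$ such that the following holds for large $T$. For every $t>0$, every $\Pi$ and $e$ as above, and every $z\in\Pi$ whose two coordinates along $\Pi$ are integers,
\[
\Pro\big[\{u^\ell(t,\cdot)<-\tfrac14\}\text{ crosses }\Rect_1(z,e)\big]\leq e^{-c\sqrt{\log r}}.
\]
\end{prop}

Only lengthwise crossings occur here, so no Russo--Seymour--Welsh theory is needed. Fix a finite $\frac1{100}$-net of the unit circle, and identify it with a set of directions in each plane.

\begin{defi}\label{d.bad}
Let $u$ be a solution. A plane $\Pi=\Pi_i(y)$ is \textbf{obstructed} at time $t$ if $\{u(t,\cdot)<-\frac14\}$ crosses some $\Rect_1(z,e)\subset\Pi$, where $e$ is in the net, $|z|\leq2R$, and the coordinates of $z$ along $\Pi$ lie in $\lfloor r/100\rfloor\Z$. Let $S_i(t)$ be the set of $y$ such that $\Pi_i(y)$ is obstructed. The time $t$ is \textbf{bad} if $|S_i(t)|\geq r^{d-2}$ for some $i$.
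\end{defi}

If $u'\leq u$, then every bad time of $u$ is a bad time of $u'$.

\subsection{Sprinkling and stability}\label{ss.stable}

Given a solution $u$, let $J$ be the solution of $\calL J=0$ for $t\geq1$ with $J(1,\cdot)=1$. By~\eqref{e.lin}, $e^{-2t}\leq J\leq e^t$. The function $J$ measures how much small perturbations of $u$ are amplified.

\begin{defi}
A solution $u$ is \textbf{$T$-stable} if $|u|<1$ for $t>0$ and $J\leq e^H$ on $[T/2,2T]\times B(T)$.
\end{defi}

We do not know whether $u^\ell$ is typically $T$-stable. It is enough to find a stable solution nearby.

\begin{prop}\label{p.sprinkling}
Assume Condition~\ref{a.f} and let $\ell>0$. For large $T$, on an event of probability at least $1-1/T$, there is a $T$-stable solution $u$ with $u^{\ell/2}\leq u\leq u^\ell$.
\end{prop}

\subsection{An ordering criterion}\label{ss.criterion}

The results of this subsection are deterministic.

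\begin{prop}\label{p.criterion}
Let $T$ be large and let $u$ be a $T$-stable solution. Suppose that the bad times in $[T/2,2T]$ have measure at most $r^2$. Then $u\geq1-1/T$ on $[T,2T]\times B(2L)$.
\end{prop}

The proof rests on two lemmas. To state them, write
\[
v=|\nabla u|,\qquad n=\frac{\nabla u}{v},\qquad\beta=\frac{1-u^2}{\sqrt2},\qquad\psi=\sqrt{v^2+\beta^2},
\]
\[
q=v^2|\nabla n|^2+\sqrt2\,\beta\,(\beta^2-v^2)_+ .
\]
By convention $v|\nabla n|=0$ where $v=0$, so that $v|\nabla n|\leq|\nabla^2u|$ everywhere. The function $\psi^2$ is twice the energy density. The function $q$ vanishes for the flat wall $u=\tanh(x_1/\sqrt2)$. We set
\[
E(t)=\int\psi^2\chi,\qquad M(t)=\int_{\{|u|\leq9/10\}}\chi,\qquad D(t)=\int_{B(2R)\cap\{|u|\leq19/20\}}q\,\chi .
\]
Thus $E$ is the energy near the origin, $M$ is the volume of the walls, and $D$ measures how far they are from flat walls.

The first lemma says that, for a stable solution, curvature dissipates energy.

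\begin{lem}\label{l.mono}
Let $T$ be large and let $u$ be $T$-stable. There is a $C^1$ function $\widetilde E\geq0$ on $[T/2,2T]$ such that
\[
\widetilde E\leq E\leq C\widetilde E+\negl\qquad\text{and}\qquad\widetilde E'\leq-\frac cH\,D+\frac3T\,\widetilde E .
\]
\end{lem}

The second says that walls with few straight pieces are curved.

\begin{lem}\label{l.poincare}
Let $T$ be large and let $u$ be a solution. If $t\geq1$ is not bad, then
\[
M(t)\leq Cr^2D(t)+\negl .
\]
\end{lem}

Together, the two lemmas make the energy decay on the time scale $r^2H=T/H^3$.

\section{Proofs of the main theorems}\label{s.proofs}

\begin{proof}[Proof of Theorem~\ref{t.quant}]
Consider the solution $u^{\ell/2}$ and fix $t>0$. Each plane contains at most $C(R/r)^2$ of the rectangles of Definition~\ref{d.bad}, and a plane with $|y|>2R$ contains none. Proposition~\ref{p.cross} and Fubini's theorem give
\[
\E|S_i(t)|\leq CR^{d-2}(R/r)^2e^{-c\sqrt{\log r}}.
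\]
Since $R/r=H^3$, Markov's inequality shows that $t$ is bad with probability at most $CH^{3d}e^{-c\sqrt{\log r}}$. We apply Fubini and Markov again and use $T/r^2=H^4$. The bad times of $u^{\ell/2}$ in $[T/2,2T]$ then have measure at most $r^2$, except with probability
\[
CH^{3d+4}e^{-c\sqrt{\log r}}\leq e^{-c'\sqrt{\log T}}.
\]
Suppose that this bound on the bad times holds, and that the event of Proposition~\ref{p.sprinkling} occurs. Let $u$ be the $T$-stable solution it provides. As $u\geq u^{\ell/2}$, the bad times of $u$ in $[T/2,2T]$ also have measure at most $r^2$. Proposition~\ref{p.criterion} gives $u^\ell\geq u\geq1-1/T$ on $[T,2T]\times B(2L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.gauss}]
For $\ell>0$, apply Theorem~\ref{t.quant} with $T=2^k$. Since $\sum_ke^{-c\sqrt k}<\infty$, the Borel--Cantelli lemma gives the claim. For $\ell<0$, the symmetry $f\mapsto-f$ shows that $u^\ell$ a.s.\ converges to $-1$.

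Let $\ell=0$. A stationary Gaussian field whose covariance tends to $0$ is mixing. The event that $u^0$ orders to $+1$ is invariant under $\Z^d$-translations, so its probability is $0$ or $1$. By symmetry, it has the same probability as the disjoint event that $-u^0$ orders to $+1$. Hence this probability is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.iid}]
The cases $p\in\{0,1\}$ are trivial. Otherwise, apply Theorem~\ref{t.gauss} to an i.i.d.\ field on $\Z^d$, with $F=\mathrm{sign}$ and with $\ell$ defined by $\Pro[f(0)+\ell>0]=p$.
\end{proof}

\section{The sharp threshold: proofs of Propositions~\ref{p.KKL} and~\ref{p.cross}}\label{s.KKL}

\subsection{The KKL-type inequality}

We recall two facts, for which see~\cite{Cha}. Let $X$ be a centered Gaussian vector with covariance matrix $\Sigma$. Let $X'$ be an independent copy, and put $X^\varrho=\varrho X+\sqrt{1-\varrho^2}\,X'$. If $\Phi$ is $C^1$ with bounded gradient, then
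\begin{equation}\label{e.var}
\Var\,\Phi(X)=\int_0^1\E\big[\nabla\Phi(X)\cdot\Sigma\,\nabla\Phi(X^\varrho)\big]\,d\varrho .
\end{equation}
If $U,V\geq0$ are measurable, Nelson's hypercontractivity theorem gives
\begin{equation}\label{e.hyper}
\E\big[U(X)V(X^\varrho)\big]\leq\|U(X)\|_{1+\varrho}\,\|V(X)\|_{1+\varrho}.
\end{equation}
Both follow from the case $\Sigma=\mathrm{Id}$ by writing $X=\sqrt\Sigma\,Z$ with $Z$ standard.

\begin{proof}[Proof of Proposition~\ref{p.KKL}]
Let $\omega:\R\to\R$ be bounded and $C^1$, with $0\leq\omega'\leq1$. We first show that
\begin{equation}\label{e.KKL}
\Var\,\omega(\overline G(f))\leq\frac{C_1}{\log m}\,\E\,\omega'(\overline G(f)),
\end{equation}
where $C_1$ depends only on the law of $f$.

\emph{Reduction to finite dimension.} If $\X=\R^d$, replace the argument of $G$ by its multilinear interpolation on a fine dyadic grid of $Q$. In both cases, then mollify the resulting function of finitely many variables. These operations preserve the Lipschitz bound and approximate $G$ pointwise. By dominated convergence, it suffices to prove~\eqref{e.KKL} when $G$ is a smooth function of finitely many values $g(x)$, with $\sum_x|\partial_xG|\leq1$.

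\emph{Influences of cells.} Let $\Phi=\omega(\overline G)$. Let $b=\lceil\sqrt m\rceil$, so that $b/m\leq m^{-1/4}$. Partition $\R^d$ into the cells $bz+[0,b)^d$, $z\in\Z^d$. For a cell $K$, put $\mu_K=\sum_{x\in K}|\partial_x\Phi|$. Then
\begin{equation}\label{e.sum}
\sum_K\mu_K\leq\omega'(\overline G)\leq1 .
\end{equation}
A given point belongs to $K-ke_i$ for at most $b$ values of $k$. So, by stationarity,
\[
\E\mu_K(f)\leq\frac1m\sum_{k=0}^{m-1}\E\sum_{x\in K-ke_i}|\partial_xG(f)|\leq\frac bm\leq m^{-1/4}.
\]
Since $\mu_K\leq1$ and $\frac2{1+\varrho}\geq1+\frac{1-\varrho}2$, it follows that
\begin{equation}\label{e.norm}
\|\mu_K(f)\|_{1+\varrho}^2\leq\big(\E\mu_K(f)\big)^{2/(1+\varrho)}\leq m^{-(1-\varrho)/8}\,\E\mu_K(f).
\end{equation}

We split the integrand of~\eqref{e.var} according to the cells containing the two indices. If the closures of the two cells are disjoint, the covariance is at most $Cb^{-\alpha}$ in absolute value. By~\eqref{e.sum}, these terms contribute at most $Cb^{-\alpha}\E\,\omega'(\overline G(f))$. For the other pairs we use $|\kappa|\leq1$ and~\eqref{e.hyper}, followed by~\eqref{e.norm} and~\eqref{e.sum}. They contribute at most
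\[
3^d\sum_K\|\mu_K(f)\|_{1+\varrho}^2\leq3^dm^{-(1-\varrho)/8}\,\E\,\omega'(\overline G(f)).
\]
Integrating over $\varrho\in[0,1]$ proves~\eqref{e.KKL}.

\emph{The tail bound.} Let $h=2\sqrt{C_1/\log m}$ and $a\geq0$. Choose $\omega$ equal to $0$ on $(-\infty,a]$ and to $h$ on $[a+2h,\infty)$. Since $\Pro[\overline G(f)\leq a]\geq1/2$, inequality~\eqref{e.KKL} yields
\[
\frac{h^2}2\,\Pro[\overline G(f)\geq a+2h]\leq\Var\,\omega(\overline G(f))\leq\frac{h^2}4\,\Pro[\overline G(f)>a].
\]
By induction, $\Pro[\overline G(f)>2jh]\leq2^{-j-1}$ for all $j\geq0$. Taking the largest $j$ with $2jh<s$ gives $\Pro[\overline G(f)\geq s]\leq2^{-s/(2h)}$.
\end{proof}

\subsection{The crossing estimate}

\begin{proof}[Proof of Proposition~\ref{p.cross}]
Let $\Pi=\Pi_i(y)$ and write $\Rect_j=\Rect_j(z,e)$. For $g\in C(\X)$, let $U[g]$ be the solution at time $t$ with datum $F(g)$. Thus $u^\ell(t,\cdot)=U[f+\ell]$. We use the following geometric fact. If a set crosses a translate of $\Rect_j$, then it crosses every translate of $\Rect_{j+1}$ in the same plane whose center is within distance $r/10$ of that of the first.

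\emph{Symmetry at level $0$.} Let $\sigma$ be the rotation by $\pi/2$ about $z$ in the directions of $\Pi$. The law of $f$ is invariant under $\sigma$ and under $f\mapsto-f$, and $F$ is odd. Hence the events
\[
\{U[f]<0\}\text{ crosses }\Rect_3\qquad\text{and}\qquad\{U[f]>0\}\text{ crosses }\sigma\Rect_3
\]
have the same probability. They are disjoint, because lengthwise crossings of these two rectangles must meet. So each has probability at most $1/2$.

\emph{Sharp threshold.} By~\eqref{e.comp}, we can choose $N$ so large that, with $Q=\X\cap[-N,N]^d$,
\begin{equation}\label{e.local}
g\geq g'\text{ on }Q\quad\Longrightarrow\quad U[g]\geq U[g']-\tfrac14\text{ on }\Rect_2 .
\end{equation}
Let $\mathcal N$ be the set of $g$ such that $\{U[g]<0\}$ does not cross $\Rect_2$. It contains $g=0$. Define
\[
G(g)=\inf_{g'\in\mathcal N}\ \sup_Q|g-g'|,\qquad m=\lfloor r/10\rfloor ,
\]
and let $\theta_k$ and $\overline G$ be as in Proposition~\ref{p.KKL}. Note that $U[\theta_kg]=U[g](\cdot+ke_i)$.

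If $\{U[f]<0\}$ does not cross $\Rect_3$, then it crosses none of the rectangles $\Rect_2+ke_i$, $0\leq k<m$. In that case $\theta_kf\in\mathcal N$ for all these $k$, and $\overline G(f)=0$. Proposition~\ref{p.KKL} therefore applies, and
\[
\Pro[\overline G(f)\geq\ell]\leq e^{-c\ell\sqrt{\log m}} .
\]

Suppose now that $\overline G(f)<\ell$. Then there are $k<m$ and $g'\in\mathcal N$ such that $\theta_kf+\ell\geq g'$ on $Q$. By~\eqref{e.local}, the set $\{U[\theta_kf+\ell]<-\frac14\}$ does not cross $\Rect_2$. Hence $\{U[f+\ell]<-\frac14\}$ does not cross $\Rect_2+ke_i$, and so it does not cross $\Rect_1$.
\end{proof}

\section{Sprinkling: the proof of Proposition~\ref{p.sprinkling}}\label{s.sprinkling}

Let $\varphi_0=u_0^\ell-u_0^{\ell/2}\geq0$. We first show that $\varphi_0$ has no large holes.

\begin{lem}\label{l.holes}
There is $\rho\leq C(\log T)^{2+4/\alpha}$ such that, for large $T$ and with probability at least $1-1/T$,
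\[
\int_{B(x,\rho)}\varphi_0\geq c\qquad\text{for all }x\in B(T^2).
\]
\end{lem}

\begin{proof}
Since $F$ is non-decreasing and not constant, there are $a<b<a+\ell/4$ with $c_0:=F(b)-F(a)>0$. The interval $I=[b-\ell,a-\ell/2]$ has positive length, and $\varphi_0(x)\geq c_0$ whenever $f(x)\in I$.

Let $N=\lceil(\log T)^2\rceil$. Choose a positive integer $K\leq CN^{2/\alpha}$ such that $|\kappa(jKe_1)|\leq N^{-2}$ for all $j\geq1$. For $x\in\R^d$, consider the vector $(f(x+jKe_1))_{0\leq j<N}$. The eigenvalues of its covariance matrix lie in $[1-\frac1N,1+\frac1N]$. Its density is therefore at most $\big(\frac{N+1}{N-1}\big)^{N/2}\leq C$ times that of $N$ independent centered Gaussian variables of variance $1+\frac1N$. Call $x$ \emph{empty} if no coordinate of this vector lies in $I$. Then $x$ is empty with probability at most $Ce^{-cN}$.

We apply Fubini's theorem, Markov's inequality and a union bound. Except with probability $CT^{2d}e^{-cN}\leq1/T$, every cube $z+[0,1)^d$, $z\in\Z^d$, that meets $B(T^2)$ contains a set of non-empty points of measure at least $1/2$. The integral of $\varphi_0$ over the translates of such a cube by $jKe_1$, $0\leq j<N$, is then at least $c_0/2$. We take $\rho=NK+\sqrt d$.
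\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.sprinkling}]
We work on the event of Lemma~\ref{l.holes}. For $s\in[0,1]$, let $u_{(s)}$ be the solution with datum $u_0^{\ell/2}+s\varphi_0$. Then $u^{\ell/2}\leq u_{(s)}\leq u^\ell$. Since $\varphi_0$ is not a.e.\ zero, we have $|u_{(s)}|<1$ for $t>0$ when $0<s<1$.

A mild solution depends smoothly on its datum in $L^\infty$. The derivative $\varphi_{(s)}=\partial_su_{(s)}$ solves the equation linearized at $u_{(s)}$, with datum $\varphi_0$. It is non-negative, and
\[
\int_0^1\varphi_{(s)}\,ds=u^\ell-u^{\ell/2}\leq2 .
\]
Hence there is $s\in(0,1)$ such that the integral of $\varphi_{(s)}$ over $[1,2T]\times B(T+1)$ is at most $CT^{d+1}$. Fix this $s$, and write $u=u_{(s)}$ and $\varphi=\varphi_{(s)}$.

As $\partial_t\varphi-\Delta\varphi\leq\varphi$, the parabolic mean value inequality gives
\[
\varphi\leq CT^{d+1}\qquad\text{on }[T/2,2T]\times B(T).
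\]
By~\eqref{e.lin} and Lemma~\ref{l.holes}, we also have $\varphi(1,\cdot)\geq ce^{-\rho^2}$ on $B(T^2)$. In other words,
\[
J(1,\cdot)=1\leq Ce^{\rho^2}\varphi(1,\cdot)+\un_{\{|x|\geq T^2\}} .
\]
By linearity and~\eqref{e.lin}, on $[T/2,2T]\times B(T)$,
\[
J\leq Ce^{\rho^2}\varphi+e^{2T}\,p_{t-1}*\un_{\{|x|\geq T^2\}}\leq Ce^{\rho^2}T^{d+1}+1 .
\]
Since $\rho^2\leq C(\log T)^{4+8/\alpha}$, the right-hand side is at most $e^H$ for large $T$.
\end{proof}

\section{A monotonicity formula: the proof of Lemma~\ref{l.mono}}\label{s.mono}

In this section $u$ is a solution with $|u|<1$, and $t\geq1$. Thus $\beta>0$, and $\psi$ is smooth and positive.

\subsection{Two pointwise estimates}

Consider the vector $\Psi=(\nabla u,\beta)\in\R^d\times(0,\infty)$, whose norm is $\psi$. Differentiating~\eqref{e.AC} gives $\calL\nabla u=0$. Also $(\partial_t-\Delta)\beta=-2u^2\beta+\sqrt2\,v^2$, and $1-u^2=\sqrt2\,\beta$. Therefore
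\[
\calL\Psi=\big(0,\ \sqrt2\,(v^2-\beta^2)\big).
\]
Let $\Phi$ be smooth and homogeneous of degree $1$ on $\R^d\times(0,\infty)$. The chain rule and Euler's identity give
\begin{equation}\label{e.chain}
\calL\,\Phi(\Psi)=\sqrt2\,(v^2-\beta^2)\,\partial_{d+1}\Phi(\Psi)-\sum_{i=1}^d\nabla^2\Phi(\Psi)(\partial_i\Psi,\partial_i\Psi).
\end{equation}

\begin{lem}\label{l.modica}
We have $v^2-\beta^2\leq Ce^{-t}\beta$.
\end{lem}

\begin{proof}
A non-negative $C^2$ function $h$ on $\R^d$ satisfies $|\nabla h|^2\leq2\|\nabla^2h\|_\infty h$. Applying this to $1\pm u$ gives $v^2\leq C\beta$. So $X=v^2/\beta-\beta$ is bounded.

We have $X=\Phi(\Psi)$ for the convex function $\Phi(p,b)=|p|^2/b-b$. By~\eqref{e.chain},
\[
\partial_tX-\Delta X\leq-\Big(3u^2-1+\sqrt2\,\big(v^2/\beta+\beta\big)\Big)X .
\]
Where $X>0$, we have $v^2/\beta>\beta$, so the factor in parentheses is at least $3u^2-1+2(1-u^2)\geq1$. Hence $e^tX_+$ is a subsolution of the heat equation, bounded on bounded time intervals. The maximum principle gives $X\leq Ce^{-t}$.
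\end{proof}

\begin{lem}\label{l.P}
Let $P=-\psi\,\calL\psi$. Then $P$ is bounded and $P\geq q-Ce^{-t}\psi^2$. Moreover, $\psi\leq C_0J$ for a constant $C_0\geq1$ depending only on $d$.
\end{lem}

\begin{proof}
Formula~\eqref{e.chain}, with $\Phi$ the Euclidean norm, gives
\[
P=|\nabla\Psi|^2-|\nabla\psi|^2+\sqrt2\,\beta\,(\beta^2-v^2).
\]
We have $|\nabla\psi|\leq|\nabla\Psi|\leq C$, so $P$ is bounded. Where $v>0$,
\[
|\nabla\Psi|^2=|\nabla v|^2+v^2|\nabla n|^2+|\nabla\beta|^2\qquad\text{and}\qquad|\nabla\psi|^2\leq|\nabla v|^2+|\nabla\beta|^2 .
\]
Hence $P\geq q-\sqrt2\,\beta\,(v^2-\beta^2)_+$ everywhere, and the lower bound follows from Lemma~\ref{l.modica}.

In particular, $\calL\psi\leq Ce^{-t}\psi$. So $\psi\exp(-C\int_1^te^{-s}ds)$ is a bounded subsolution for $\calL$. At time $1$ it is at most $C=CJ$. The comparison principle gives $\psi\leq C_0J$.
\end{proof}

\subsection{The weighted energy}

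\begin{proof}[Proof of Lemma~\ref{l.mono}]
Define
\[
w=\log\frac{C_0J}{\psi}\geq0,\qquad Y=e^{-w/H}\in(0,1],\qquad\widetilde E=\int\psi^2Y\chi .
\]

\emph{Comparison with $E$.} Clearly $\widetilde E\leq E$. Since $u$ is $T$-stable and $2R\leq T$, for $t\in[T/2,2T]$ we have
\begin{equation}\label{e.Y}
Y\geq c\qquad\text{on }B(2R)\cap\{\psi\geq e^{-H}\}.
\end{equation}
The complement of this set contributes $\negl$ to $E$. Hence $E\leq C\widetilde E+\negl$.

\emph{Evolution equations.} Write $u_t=\partial_tu$. Equation~\eqref{e.AC} gives the usual energy identity
\[
\partial_t\psi^2=2\,\dv(u_t\nabla u)-2u_t^2 .
\]
From $\calL J=0$ and $\calL\psi=-P/\psi$ we obtain
\[
\partial_tw=\Delta w+2\nabla\log\psi\cdot\nabla w+|\nabla w|^2+P/\psi^2 .
\]
Consequently,
\[
\psi^2\partial_tY=\dv(\psi^2\nabla Y)-\frac YH\Big(\big(1+\tfrac1H\big)\psi^2|\nabla w|^2+P\Big).
\]
On bounded time intervals, $J$ is bounded below and has bounded derivatives. So $\psi\nabla w$ and $\psi\,\partial_tw$ are bounded, and we may differentiate $\widetilde E$ under the integral and integrate by parts. This gives
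\begin{align*}
\widetilde E'={}&-2\int u_t\nabla u\cdot(\chi\nabla Y+Y\nabla\chi)-\int\psi^2\nabla Y\cdot\nabla\chi\\
&-\int\Big(2u_t^2+\big(\tfrac1H+\tfrac1{H^2}\big)\psi^2|\nabla w|^2+\tfrac PH\Big)Y\chi .
\end{align*}

\emph{The cross terms.} We have $\nabla Y=-Y\nabla w/H$, $v\leq\psi$ and $|\nabla\chi|\leq\chi/L$. The sum of the integrands in the first line is thus at most $Y\chi$ times
\[
\frac{2|u_t|\psi|\nabla w|}H+\frac{2|u_t|\psi}L+\frac{\psi^2|\nabla w|}{HL}
\leq2u_t^2+\Big(\frac1{H^2}+\frac1H\Big)\psi^2|\nabla w|^2+\frac{2\psi^2}{L^2}.
\]
Recalling that $L^2=T$, we get
\[
\widetilde E'\leq-\frac1H\int PY\chi+\frac2T\,\widetilde E .
\]
By Lemma~\ref{l.P}, $\int PY\chi\geq\int qY\chi-Ce^{-t}\widetilde E$. On $\{|u|\leq19/20\}$ we have $\psi\geq\beta\geq e^{-H}$, so~\eqref{e.Y} gives $\int qY\chi\geq cD$. Finally, $Ce^{-t}\leq1/T$ for $t\geq T/2$ and $T$ large.
\end{proof}

\section{Slicing by planes: the proof of Lemma~\ref{l.poincare}}\label{s.slicing}

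Fix a time $t\geq1$ that is not bad, and drop it from the notation. Let $\vartheta:\R\to[0,1]$ be smooth, compactly supported in $(-\frac12,-\frac14)$, and equal to $1$ near $-\frac38$. Define
\[
A=\int\vartheta(u)\,v\,\chi,\qquad K=\int\vartheta(u)\,v|\nabla n|\,\chi .
\]
By the coarea formula, $A$ is an average of the weighted areas of level sets of $u$, and $K$ dominates their total curvature. We first bound $A$ by $K$, and then $M$ by $A$ and $D$.

\subsection{Area is controlled by curvature}

\begin{lem}\label{l.area}
We have $A\leq CrK+\negl$.
\end{lem}

\begin{proof}
For $y\in\R^{d-2}$, let
\[
A_i(y)=\int_{\Pi_i(y)}\vartheta(u)\,n_i\,\partial_iu\;\chi\ \geq0 .
\]
Since $\sum_in_i\partial_iu=v$, we have $A=\sum_i\int A_i(y)\,dy$. We treat the two kinds of planes separately.

\emph{Unobstructed planes.} Let $\Pi=\Pi_i(y)$ with $y\notin S_i$. Let $s\in(-\frac12,-\frac14)$ be a regular value of $u|_\Pi$. Let $\gamma:\R\to\Pi$ be a unit-speed parametrization of a component of $\{u=s\}\cap\Pi$, periodic if the component is closed. We claim that
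\begin{equation}\label{e.turn}
\gamma(\tau)\in B(R)\quad\Longrightarrow\quad\int_{\tau-r}^{\tau+r}|\gamma''|\geq\frac1{100}.
\end{equation}
Suppose not. Then $|\gamma(\tau+\tau')-\gamma(\tau)-\tau'\gamma'(\tau)|\leq r/100$ for $|\tau'|\leq r$. Choose $z$ and $e$ as in Definition~\ref{d.bad}, with $|z-\gamma(\tau)|\leq r/100$ and $|e-\gamma'(\tau)|\leq1/100$. Then $\gamma(\tau+\tau')$ is within $3r/100$ of $z+\tau'e$ for $|\tau'|\leq r$. So $\{u<-\frac14\}$ crosses $\Rect_1(z,e)$, which contradicts $y\notin S_i$.

Multiply~\eqref{e.turn} by $\chi(\gamma(\tau))$ and integrate in $\tau$, over one period if $\gamma$ is periodic. The weight $\chi$ changes by a factor at most $e$ over a distance $r\leq L$. Summing over components, we obtain
\[
\int_{\{u=s\}\cap\Pi\cap B(R)}\chi\leq Cr\int_{\{u=s\}\cap\Pi}|\gamma''|\,\chi ,
\]
where both integrals are with respect to length. Let $\nabla_\Pi u$ be the gradient of $u|_\Pi$. Differentiating $u\circ\gamma=s$ twice and using $\gamma'\cdot n=0$ gives
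\[
|\gamma''|\,|\nabla_\Pi u|=|\nabla^2u(\gamma',\gamma')|\leq v|\nabla n| .
\]
Now multiply the previous inequality by $\vartheta(s)$ and integrate in $s$. We use Sard's theorem, the coarea formula in $\Pi$, and the bound $n_i\partial_iu\leq|\nabla_\Pi u|\leq C$. This yields
\[
A_i(y)\leq Cr\int_\Pi\vartheta(u)\,v|\nabla n|\,\chi+C\int_{\Pi\setminus B(R)}\chi .
\]
Integrating over $y\notin S_i$ gives
\begin{equation}\label{e.free}
\int_{\R^{d-2}\setminus S_i}A_i\leq CrK+\negl .
\end{equation}
If $d=2$, then $S_i$ is empty because $t$ is not bad, and the proof is complete.

\emph{Obstructed planes.} Let $d\geq3$. There are few obstructed planes, but we must check that they do not carry most of the area. For $j\notin\{i,i+1\}$, consider the vector field $Z=(\partial_iu)e_j-(\partial_ju)e_i$. It satisfies $\dv Z=0$, $Z\cdot\nabla u=0$ and $|Z|\leq v$.

The field $V=\vartheta(u)n_i\chi Z$, extended by $0$ where $v=0$, is Lipschitz. Both $V$ and its derivatives decay exponentially. Its divergence vanishes a.e.\ on $\{v=0\}$ and equals $\vartheta(u)Z\cdot\nabla(n_i\chi)$ elsewhere. Its $j$-th component is the integrand of $A_i$, and its only other component is parallel to $\Pi_i(y)$. Therefore $A_i\in W^{1,1}(\R^{d-2})$ and
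\[
\partial_jA_i(y)=\int_{\Pi_i(y)}\dv V,\qquad\text{so that}\qquad\|\nabla A_i\|_{L^1}\leq C\,(K+A/L).
\]
We apply H\"older's inequality and the Sobolev inequality in $\R^{d-2}$, which for $d=3$ reads $\|A_i\|_\infty\leq\|A_i'\|_{L^1}$. Since $|S_i|<r^{d-2}$,
\begin{equation}\label{e.obs}
\int_{S_i}A_i\leq C|S_i|^{1/(d-2)}\|\nabla A_i\|_{L^1}\leq CrK+\frac{Cr}L\,A .
\end{equation}
Add~\eqref{e.free} and~\eqref{e.obs}, and sum over $i$. As $r/L=H^{-2}$, the last term can be absorbed for large $T$.
\end{proof}

\subsection{From level sets to walls}

\begin{proof}[Proof of Lemma~\ref{l.poincare}]
Let $x$ satisfy $|u(x)|\leq9/10$. We claim that
\begin{equation}\label{e.core}
\int_{B(x,21)}\Big(\vartheta(u)\,v+\un_{\{|u|\leq19/20\}}\,q\Big)\geq c .
\end{equation}
Recall that $u$, $v$ and $\beta$ are $C$-Lipschitz, and note that $\beta\geq2/15$ on $\{|u|\leq9/10\}$.

Suppose first that some $x'\in B(x,20)$ has $|u(x')|\leq9/10$ and $v(x')\leq\beta(x')/2$. On a ball of radius $c$ around $x'$, we then have $|u|\leq19/20$ and $v\leq3\beta/4$. Hence $q\geq c$ on this ball, and~\eqref{e.core} holds.

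Otherwise, $v\geq1/15$ on $B(x,20)\cap\{|u|\leq9/10\}$. Follow the unit-speed gradient line of $u$ from $x$, in the direction in which $u$ approaches $-3/8$. It reaches this level after a length at most $15(\frac9{10}+\frac38)<20$. On a ball of radius $c$ around the endpoint we have $\vartheta(u)v\geq c$, and~\eqref{e.core} holds again.

Multiply~\eqref{e.core} by $\chi(x)$ and integrate over $B(R)\cap\{|u|\leq9/10\}$. This gives
\[
M\leq C(A+D)+\negl .
\]
Since $\vartheta(u)$ vanishes where $|u|>9/10$, and $v|\nabla n|$ is bounded, the Cauchy--Schwarz inequality on $B(2R)$ gives $K\leq\sqrt{MD}+\negl$. By Lemma~\ref{l.area},
\[
M\leq Cr\sqrt{MD}+CD+\negl\leq\tfrac12M+Cr^2D+\negl .\qedhere
\]
\end{proof}

\section{The ordering criterion: the proof of Proposition~\ref{p.criterion}}\label{s.criterion}

We need one more estimate, which says that the energy away from the walls is controlled by their volume.

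\begin{lem}\label{l.tails}
Let $T\geq4$. For any solution and any $1\leq t_0\leq t_1$,
\[
\int_{t_0}^{t_1}E\leq E(t_0)+C\int_{t_0}^{t_1}M .
\]
\end{lem}

\begin{proof}
Let $W(u)=\frac14(1-u^2)^2=\frac12\beta^2$, so that $\partial_tu=\Delta u-W'(u)$. Then
\[
\frac d{dt}\int W(u)\chi=-\int\big(W''(u)v^2+W'(u)^2\big)\chi-\int W'(u)\nabla u\cdot\nabla\chi .
\]
We have $W''(u)=3u^2-1$ and $W'(u)^2=2u^2\beta^2$. So $W''(u)v^2+W'(u)^2$ is at least $\psi^2$ where $|u|\geq9/10$, and at least $\psi^2-C$ elsewhere. Moreover $|W'(u)|v\leq\psi^2$ and $L\geq2$. Hence
\[
\frac d{dt}\int W(u)\chi\leq-\frac12E+CM .
\]
Integrate in time and use $0\leq\int W(u)\chi\leq E/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.criterion}]
Let $T/2\leq t_0\leq t_1\leq2T$. Lemma~\ref{l.mono} implies
\begin{equation}\label{e.gronwall}
\widetilde E(t_1)\leq C\widetilde E(t_0)\qquad\text{and}\qquad\int_{t_0}^{t_1}D\leq CH\widetilde E(t_0).
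\end{equation}
At times that are not bad, we bound $M$ by Lemma~\ref{l.poincare}. At bad times $t\in[t_0,t_1]$, we use
\[
M(t)\leq CE(t)\leq C\widetilde E(t_0)+\negl .
\]
The bad times have measure at most $r^2$. Therefore
\[
\int_{t_0}^{t_1}M\leq Cr^2H\,\widetilde E(t_0)+\negl .
\]
Together with~\eqref{e.gronwall} and Lemma~\ref{l.tails}, this gives
\[
(t_1-t_0)\,\widetilde E(t_1)\leq C\int_{t_0}^{t_1}E\leq Cr^2H\,\widetilde E(t_0)+\negl .
\]

Split $[T/2,T]$ into $\lceil H\rceil$ intervals of equal length. Since $r^2H=T/H^3$, each of these intervals $[t_0,t_1]$ satisfies, for large $T$,
\[
\widetilde E(t_1)\leq CH^{-2}\widetilde E(t_0)+\negl\leq e^{-1}\widetilde E(t_0)+\negl .
\]
As $\widetilde E(T/2)\leq CL^d$, we obtain $\widetilde E(T)\leq CL^de^{-H}+\negl=\negl$. By~\eqref{e.gronwall} and Lemma~\ref{l.mono}, it follows that $E=\negl$ on $[T,2T]$.

Suppose that $|u(t,x)|\leq1-1/T$ for some $(t,x)\in[T,2T]\times B(2L)$. Then $\beta\geq c/T$ on a ball of radius $c/T$ around $x$, and $\chi\geq c$ there. So $E(t)\geq cT^{-d-2}$, which is impossible for large $T$. Hence $|u|>1-1/T$ on the connected set $[T,2T]\times B(2L)$, and $u$ has constant sign on it.

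If this sign were negative, every plane $\Pi_i(y)$ with $|y|\leq L$ would be obstructed at every $t\in[T,2T]$. All these times would then be bad. This contradicts the hypothesis, since $T>r^2$. So $u>1-1/T$ on $[T,2T]\times B(2L)$.
\end{proof}

\end{document}
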